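\documentclass{amsart}
\usepackage{amssymb, tikz}
\usepackage[hidelinks]{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{claim}[thm]{Claim}
\DeclareMathOperator{\CAT}{CAT}
\DeclareMathOperator{\Cay}{Cay}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}

\title[Shortcuts and finite extensions]{Strong shortcuts, finite extensions, \\ and isometric cycles in every Cayley graph}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We construct a torsion-free group that has a $\CAT(0)$ subgroup of index two, although every one of its Cayley graphs contains arbitrarily long isometrically embedded cycles. So the strong shortcut property is not a commensurability invariant or a quasi-isometry invariant of groups, and a finite extension of a $\CAT(0)$ group need not be $\CAT(0)$.
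\end{abstract}

\maketitle

\section{Introduction}

A connected graph is \emph{shortcut} when its isometrically embedded cycles have bounded length. It is \emph{strongly shortcut} when, for some $\lambda>1$, its $\lambda$-biLipschitz cycles have bounded length. A group is \emph{(strongly) shortcut} when it acts properly and cocompactly on a (strongly) shortcut graph. These notions are due to Hoda \cite{Hod22}. He proved that a group is strongly shortcut if and only if at least one of its Cayley graphs is, and that all $\CAT(0)$ groups are strongly shortcut \cite[Theorems~C and~D]{Hod24}. (A \emph{$\CAT(0)$ group} is one that acts properly and cocompactly by isometries on a $\CAT(0)$ space.)

Hoda and Riley \cite{HR24} showed that ``at least one'' cannot be replaced by ``every'': the strongly shortcut group $F_2\times F_2$ has a Cayley graph that is not shortcut. In their example a change of generators removes the defect. We show that a group commensurable to a strongly shortcut group can have the same defect for all generating sets, and indeed for all geometric actions on graphs.

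\begin{thm}\label{main}
There is a finite $2$-complex $L$ with the following properties.
\begin{enumerate}
\item Some connected double cover $L_0$ of $L$ has a nonpositively curved piecewise Euclidean metric.
\item Suppose $G=\pi_1L$ acts properly and cocompactly on a connected graph $\Gamma$, for instance on any of its Cayley graphs. Then there exists $C>0$ such that, for all sufficiently large $n$, the graph $\Gamma$ has an isometrically embedded cycle of length between $n/C$ and $Cn$.
\end{enumerate}
\end{thm}

The complex $L$ is aspherical, so $G$ is torsion-free. Neither the index nor the dimension can be lowered. The subgroup $G_0=\pi_1L_0$ is $\CAT(0)$, and so has a strongly shortcut Cayley graph. It also displays the phenomenon of \cite{HR24}. To see this, take a finite symmetric generating set $A$ for $G$ that is disjoint from $G_0$. Then $\Cay(G,A)$ is bipartite, and alternate vertices of an isometric cycle in it form an isometric cycle in $\Cay(G_0,A^2\setminus\{1\})$. Therefore:

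\begin{cor}
The group $G_0$ has a strongly shortcut Cayley graph and a Cayley graph that is not shortcut. Its index-two overgroup $G$ is not a shortcut group. So neither the shortcut property nor the strong shortcut property of groups is invariant under commensurability or under quasi-isometry.
\end{cor}

Cashen, Hoda, and Woodhouse \cite{CHW22} found the first groups whose asymptotic cones are all simply connected and yet can contain isometrically embedded circles. Hoda and Riley added an example with quadratic Dehn function. In both papers the circles come from one particular generating set, and \cite{CHW22} leaves open whether a group with simply connected cones can fail to be strongly shortcut. The cones of our group are biLipschitz to $\CAT(0)$ spaces, and Theorem~\ref{main} supplies isometric cycles at every scale. Therefore:

\begin{cor}
The group $G$ has quadratic Dehn function. For every finite generating set, every asymptotic cone of $G$ is contractible and contains an isometrically embedded circle.
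\end{cor}

Since $\CAT(0)$ groups are strongly shortcut, we also get the following, of which we know no earlier example.

\begin{cor}
There is a group that is not $\CAT(0)$ but has a $\CAT(0)$ subgroup of index two.
\end{cor}

Here is the idea. We build a triangulated disc containing two winding bands that cross in a large grid. The disc has two nonpositively curved metrics. In each, one band is wide and everything else is tiny. We replace every triangle by a torus, so that the disc appears at all scales in the universal cover. The complex $L_0$ has one copy of the resulting space for each metric. In $L$ there is only one copy, and relations in $G$ force every word metric to see both bands as wide. The disc then resembles a large bottle with a narrow neck, and a shortest loop enclosing most of the grid is isometric. The main difficulty is that the relations control a word metric only along flats. Proposition~\ref{key} shows that this is enough.

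Several ingredients come from elsewhere. Our union of tori is a level set of the Morse function of Bestvina and Brady \cite{BB97}, and Crisp \cite{Cri02} studied $\CAT(0)$ metrics on complexes of this kind. The two metrics are found by Thurston's method for circle patterns \cite[Chapter~13]{Thu}; see also \cite{CL03}. Using conjugacies to constrain translation lengths goes back to Gersten \cite{Ger94}. Bridson \cite{Bri01} used translation lengths to show that $\CAT(0)$ dimension can drop on passing to a subgroup of finite index.

\section{Proof}

We use standard facts about $\CAT(0)$ spaces from \cite{BH99}. No attempt is made to optimize constants.

\subsection*{A disc with two metrics}

Let $N=2000$. Draw two arcs across an oriented disc $D$ as in Figure~\ref{snakes}. The first winds through $N$ \emph{rows} and the second through $N$ \emph{columns}. Each row crosses each column once, and there are no other intersections. Thicken the arcs to bands $B_1$ and $B_2$. These overlap in $N^2$ squares $Q_{jk}$, where $j$ is the row and $k$ is the column. Let $Q$ be the union of the $Q_{jk}$. The squares cut the bands into rectangles, which we call \emph{ladders}. The closures of the components of $D\setminus(B_1\cup B_2)$ are disjoint discs, which we call \emph{faces}. Let $q$ be the number of faces, and let $m=300q$.

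\begin{figure}[ht]
\begin{tikzpicture}[scale=0.65]
\draw[rounded corners=10pt] (-0.6,-0.6) rectangle (5.6,5.6);
\draw[line width=4pt, red, opacity=0.5] (-0.6,1) -- (4.5,1) arc (-90:90:0.5) -- (0.5,2) arc (270:90:0.5) -- (4.5,3) arc (-90:90:0.5) -- (-0.6,4);
\draw[line width=4pt, blue, opacity=0.5] (1,-0.6) -- (1,4.5) arc (180:0:0.5) -- (2,0.5) arc (180:360:0.5) -- (3,4.5) arc (180:0:0.5) -- (4,-0.6);
\node[left] at (-0.6,1) {$B_1$};
\node[below] at (1,-0.6) {$B_2$};
\end{tikzpicture}
\caption{The disc $D$ and its two bands, drawn with $N=4$.}
\label{snakes}
\end{figure}

Triangulate $D$ as follows. Cut each $Q_{jk}$ by a diagonal. Divide each ladder into a row of $m$ squares and cut these by parallel diagonals. Divide each arc in which a face meets $\partial D$ into $m$ edges. Each face is now a $p$-gon for some $p\geq m$. Give it $m+1$ concentric $p$-cycles, called \emph{rings}, of which the outermost is its boundary. Divide the annulus between each pair of consecutive rings into $p$ squares by \emph{radial} edges, and cut these squares by parallel diagonals. Finally, cone the innermost ring to a central vertex. Call the triangles of these cones \emph{central} and all other triangles \emph{ordinary}.

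Each triangle of $B_i$ has two edges that cross $B_i$, called \emph{rungs}, and one edge on a side of $B_i$, called a \emph{rail}. The band $B_i$ separates $D$ into two closed discs $R_i^0$ and $R_i^1$. Let $\chi_i\colon D\to[0,1]$ be affine on triangles and equal to $\epsilon$ on $R_i^\epsilon$. Then $(\chi_1,\chi_2)$ identifies each $Q_{jk}$ with $[0,1]^2$, and we use these coordinates to measure subsets of $Q$. Call a vertex of $R_i^\epsilon$ \emph{free} if it lies on $\partial D$, a \emph{side} vertex if it lies on $B_i$ but not on $\partial D$, and \emph{inner} otherwise.

\begin{lem}\label{pattern}
There exists $\delta\in(0,\pi/2)$ such that each $R=R_i^\epsilon$ has a piecewise Euclidean metric in which all triangles are acute, the angle sum at each inner vertex is at least $2\pi+\delta$, and the angle sum at each side vertex is at least $\pi+\delta$.
\end{lem}

\begin{proof}
Put $\Theta_v=2\pi$ for inner vertices and $\Theta_v=\pi$ for side vertices. Let $I$ be a nonempty set of non-free vertices of $R$, and let $t_j$ be the number of triangles of $R$ with exactly $j$ vertices in $I$. We first show that
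\begin{equation}\label{hall}
\Phi(I):=\frac{\pi}{2}t_1+\pi(t_2+t_3)>\sum_{v\in I}\Theta_v.
\end{equation}

Assign provisional angles: $\pi/3$ at each corner of an ordinary triangle, and $2\pi/p$, $\pi/2-\pi/p$, $\pi/2-\pi/p$ in a central triangle of a $p$-gon. The provisional sum at a non-free vertex $v$ is at least $\Theta_v$, except on the innermost rings, where it falls short by $2\pi/p$. So the total shortfall is at most $2\pi q$. Call an edge or triangle \emph{mixed} if it has vertices both in and out of $I$. Every triangle contributes at least as much to $\Phi(I)$ as to the provisional sum over $I$. A mixed triangle contributes strictly more, and a mixed ordinary triangle at least $\pi/6$ more. So \eqref{hall} holds if more than $12q$ ordinary triangles are mixed.

Suppose not. Then at most $24q<m$ edges of ordinary triangles are mixed, so we can mark, in each face of $R$, a ring with no mixed edge. If two faces lie on opposite sides of a ladder in $R$, then their marked rings are joined by $m$ disjoint paths of radial edges and rungs. One of these paths has no mixed edge, so the two rings are both contained in $I$ or both disjoint from $I$. Likewise, the marked ring of a face meeting $\partial D$ is joined to free vertices by $m$ disjoint radial paths, and so is disjoint from $I$. As the faces of $R$ are connected through ladders, all marked rings are disjoint from $I$.

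Hence every vertex of $I$ on an innermost ring has a mixed edge on its radial path. So there are at most $24q$ such vertices, and their total shortfall is at most $48\pi q/m<\pi/6$. If there is such a vertex, then some ordinary triangle is mixed. If there is none, then $I$ has no shortfall, and some triangle is mixed because $R$ is connected. In both cases \eqref{hall} follows.

Choose $\delta$ so small that \eqref{hall} holds for all $R$ and $I$ with $\Theta_v+\delta$ in place of $\Theta_v$. Given weights $r_v>0$, give each edge $uv$ the length $(r_u^2+r_v^2)^{1/2}$. The angle at $u$ in a triangle $uvw$ has cosine
\[ \frac{r_u^2}{\sqrt{(r_u^2+r_v^2)(r_u^2+r_w^2)}}. \]
So all triangles are acute. Lowering $r_u$ towards $0$ raises this angle towards $\pi/2$ and lowers the angles at $v$ and $w$. Write $\theta_v$ for the angle sum at $v$.

Start with all weights equal to $1$, and visit the non-free vertices in cyclic order forever. If $\theta_v<\Theta_v+\delta$ on a visit to $v$, lower $r_v$ until equality holds. This is possible by \eqref{hall} for $I=\{v\}$. Once $r_v$ has been lowered, $\theta_v\leq\Theta_v+\delta$ at all later times. The weights decrease, and so converge. If the set $I$ of vertices whose weights tend to $0$ were nonempty, then $\sum_{v\in I}\theta_v$ would tend to $\Phi(I)>\sum_{v\in I}(\Theta_v+\delta)$, which is impossible. So the limiting weights are positive. As $\theta_v\geq\Theta_v+\delta$ just after each visit to $v$, they give the required metric.
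\end{proof}

For $i=1,2$ define a metric $|\cdot|_i$ on $D$ as follows. Give $R_i^0$ and $R_i^1$ the metrics of Lemma~\ref{pattern}, scaled down by a large factor, and give every rung of $B_i$ length $1$. The triangles of $B_i$ are then isosceles with base angles close to $\pi/2$, and each side vertex receives two base angles. So for a large enough scaling factor, all triangles of $D$ are acute, every interior vertex of $D$ has angle sum at least $2\pi$, and the edges other than the rungs of $B_i$ have total length at most $1/2$.

On the vectors in the plane of each triangle, define the norm $M=\max\{|\cdot|_1,|\cdot|_2\}$. Exactly two rungs of each band lie on $\partial D$, and the triangles of $B_i$ have height at least $1/2$ in the $i$-th metric. So
\begin{equation}\label{sizes}
\sum_{e\subset\partial D}M(e)\leq5 \qquad\text{and}\qquad |d\chi_i(\xi)|\leq2M(\xi)\ \text{ for all vectors }\xi.
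\end{equation}

\subsection*{The group}

Let $V$ be the vertex set of $D$, and embed $D$ in $\R^V$ by barycentric coordinates. For a simplex $\sigma$ of $D$, let
\[ T_\sigma=\Bigl\{x\in(\R/2\Z)^V : x_v=0\text{ for }v\notin\sigma,\ \sum_v x_v=1\Bigr\}. \]
This is the image of the affine span of $\sigma$. It is a point, a circle, or a torus, and $T_\sigma\cap T_{\sigma'}=T_{\sigma\cap\sigma'}$. For a subcomplex $D'$ of $D$, let $K(D')$ be the union of the $T_\sigma$ with $\sigma\subset D'$, and put $K=K(D)$. Both metrics on $D$ extend to $K$ so that every torus is flat. Each $\chi_i$ extends to the map $K\to\R/2\Z$ given by $x\mapsto\sum_{v\in R_i^1}x_v$.

The link of the point $T_v$ in $K$ has two vertices $e^+$ and $e^-$ for each edge $e$ of $D$ at $v$. A triangle with angle $\theta$ between its edges $e$ and $e'$ at $v$ contributes a circle of length $2\pi$. This circle has edges $e^\pm e'^\pm$ of length $\theta$ and edges $e^\pm e'^\mp$ of length $\pi-\theta>\theta$. So forgetting signs maps the link of $T_v$ in $K$ to the link of $v$ in $D$ without increasing lengths.

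\begin{lem}\label{npc}
Both metrics on $K$ are nonpositively curved, and each $T_\sigma$ is locally convex.
\end{lem}

\begin{proof}
We check that embedded cycles in links have length at least $2\pi$. Away from the points $T_v$, a link is a union of arcs of length $\pi$ with common endpoints. So consider an embedded cycle in the link of $T_v$, and its image in the link of $v$ in $D$. The latter link is an arc, or a circle of length at least $2\pi$. If the image is essential, we are done.

Otherwise the image lifts to a closed walk in a line. At a vertex where the walk attains its maximum, the two incident edges of the cycle come from the same triangle, and so have total length $\pi$. The same holds at a minimum. If these two pairs of edges are disjoint, we are done. If they are not, then the walk stays in one edge, and the cycle is the circle contributed by one triangle.

Finally, a circle of length $2\pi$ in a graph of girth at least $2\pi$ is isometrically embedded. This gives local convexity.
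\end{proof}

For each triangle $\sigma$, view $\pi_1T_\sigma$ as a lattice $\Lambda_\sigma$ of vectors in the plane of $\sigma$. Choose finitely many nonzero $g\in\Lambda_\sigma$ such that the vectors $g/M(g)$ are $\frac1{100}$-dense, with respect to $M$, in the unit circle of $M$. By passing to multiples, arrange that $|g|_1,|g|_2>1$. Represent each chosen $g$ by a closed straight line $\ell_g$ in $T_\sigma$, and put $c=c(g)=\lceil M(g)\rceil$. Then $M(g)\leq c\leq2M(g)$, and the triples
\begin{equation}\label{triples}
(|g|_1,|g|_2,c)\qquad\text{and}\qquad(c,c,|g|_i)\quad(i=1,2)
\end{equation}
satisfy the strict triangle inequalities.

To build $L$, start with $K$ and a circle $z$. For each $\sigma$ and each chosen $g$, add two tori $P_g$ and $P'_g$. In each, take closed straight lines representing $u$, $v$, and $u+v$, where $u,v$ is a basis of its fundamental group. Then add six annuli, which join
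\begin{itemize}
\item the curves $u$, $v$, $u+v$ in $P_g$ to $\ell_g$, $\ell_g$, $z^c$, respectively, and
\item the curves $u$, $v$, $u+v$ in $P'_g$ to $z^c$, $z^c$, $\ell_g$, respectively.
\end{itemize}

The double cover $L_0$ has two copies, numbered $1$ and $2$, of each of $K$, $z$, $P_g$, and $P'_g$. The lifts of each annulus from $v\subset P_g$ to $\ell_g$ join copies with different numbers. The lifts of all other annuli join copies with the same number. This cover is connected.

Give the $i$-th copy of $K$ the metric $|\cdot|_i$, and give both copies of $z$ length $1$. By \eqref{triples}, the $i$-th copies of $P_g$ and $P'_g$ have flat metrics in which $(u,v,u+v)$ have lengths $(|g|_i,|g|_{3-i},c)$ and $(c,c,|g|_i)$, respectively. Every annulus of $L_0$ now joins two closed local geodesics of equal length, and we make it a flat cylinder. Attaching such cylinders preserves nonpositive curvature \cite[II.11.13]{BH99}. This proves part~(1) of Theorem~\ref{main}.

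The universal cover $\widetilde L$ is a $\CAT(0)$ tree of spaces. The group $G$ acts on it by piecewise linear homeomorphisms, and $G_0$ acts by isometries. Fix a component $X\subset\widetilde L$ of the preimage of $K$. It is a convex copy of the universal cover of $K$. A \emph{flat} will mean a component of the preimage in $X$ of a $2$-torus $T_\sigma$. Flats are convex Euclidean planes, oriented by $D$. The closure of each component of $\widetilde L\setminus X$ is contractible and meets $X$ in a straight line in a flat.

\subsection*{Lengths and winding numbers}

Now let $\Gamma$ be as in part~(2). As $G$ is torsion-free, it acts freely on $\Gamma$. Choose a $G$-equivariant piecewise linear map $\iota\colon\Gamma\to\widetilde L$. It is a quasi-isometry, and it has a $G$-equivariant coarse inverse $\kappa$ taking values in the vertices of $\Gamma$. The stable length $\|g\|=\lim_k d_\Gamma(x,g^kx)/k$ is conjugacy invariant and homogeneous, and it is subadditive on commuting elements. Put $\tau=\|z\|$. This is positive, since $z$ acts on $\widetilde L$ as a hyperbolic isometry. Define a $G$-invariant pseudometric on $\widetilde L$ by
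\[ d(x,y)=d_\Gamma(\kappa x,\kappa y)/\tau. \]
Let $\nu$ be the seminorm on the plane of each triangle $\sigma$ that extends $\|\cdot\|/\tau$ from $\Lambda_\sigma$.

\begin{lem}\label{norms}
We have $\frac13M\leq\nu\leq5M$. Moreover, for every $\varepsilon>0$ there exists $C_\varepsilon$ such that, for all $x$ and $y$ in a common flat,
\[ |d(x,y)-\nu(y-x)|\leq\varepsilon\,\nu(y-x)+C_\varepsilon. \]
\end{lem}

\begin{proof}
For a chosen $g$, the torus $P_g$ gives $c\leq2\nu(g)$, and $P'_g$ gives $\nu(g)\leq2c$. So $\frac12M(g)\leq\nu(g)\leq4M(g)$. By density, $U=\max\nu/M$ satisfies $U\leq4+U/100$, and so $U\leq5$. By density again, $\nu/M\geq\frac12-\frac5{100}>\frac13$.

There are finitely many orbits of flats, and $\Lambda_\sigma$ acts cocompactly on each flat over $T_\sigma$. The triangle inequality gives $d(x,x+g)\geq\nu(g)$ for $g\in\Lambda_\sigma$, and the lower bound on $d$ follows. For the upper bound, fix $\eta>0$ and finitely many lattice vectors $g$ with $\eta$-dense directions. Write $y-x=kg+\xi$, where $g$ is one of them, $k\geq0$ is an integer, and $\nu(\xi)\leq\eta\,\nu(y-x)+O_\eta(1)$. By definition of stable length, $d(x,x+kg)\leq(1+\eta)\nu(kg)+O_\eta(1)$. The remaining distance is $O(\nu(\xi)+1)$. Now take $\eta$ small.
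\end{proof}

Almost every point $o$ of a flat $F$ has a neighbourhood in $\widetilde L$ that is contained in $F$. For such a point,
\[ H_1(\widetilde L\setminus o)\cong H_2(\widetilde L,\widetilde L\setminus o)\cong\Z. \]
The \emph{winding number} about $o$ of a loop that misses $o$ is its class in this group. For a piecewise linear loop, this is the multiplicity at $o$ of any $2$-chain that the loop bounds. Nearest-point projection to $F$ retracts $\widetilde L\setminus o$ onto $F\setminus o$. So it is also the usual winding number about $o$ of the projected loop in the plane $F$.

For odd $n$, the formula $x\mapsto nx$ defines a map $D\to K$. Fix a lift $\phi_n\colon D\to X$. It dilates each triangle $\sigma$ by a factor of $n$ onto a triangle in a flat over $T_\sigma$. In particular, the images of distinct triangles have disjoint interiors. For a closed edge-path $\gamma$ in $\Gamma$, define $w_\gamma^n\colon D\to\Z$ almost everywhere by letting $w^n_\gamma(o)$ be the winding number of $\iota\gamma$ about $\phi_n(o)$.

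On each triangle, $w_\gamma^n$ is the winding number function of a planar loop of length $O(|\gamma|/n)$. Such a function has total variation at most the length of the loop and vanishes outside its convex hull. This has two consequences.
\begin{enumerate}
\item[(W1)] The support of $w_\gamma^n$ has area $O(|\gamma|^2/n^2)$.
\item[(W2)] The functions $w_\gamma^n$ with $|\gamma|\leq26\tau n$ form a precompact subset of $L^1(D)$, by compactness for functions of bounded variation \cite[Theorem~3.23]{AFP00}.
\end{enumerate}

The constants here depend on $\Gamma$. The point of the next proposition is that its constant does not. The band $B_i$ is a row of squares. Identify it with a rectangle made of unit squares, with coordinates $(x,y)$ such that $y=\chi_i$.

\begin{prop}\label{key}
Let $n$ run through an infinite set of odd integers, and let $\gamma_n$ be closed edge-paths in $\Gamma$ with $|\gamma_n|\leq26\tau n$. Suppose $w^n_{\gamma_n}\to w$ in $L^1(D)$. Then, for $i=1,2$ and every smooth function $h$ with $|h|\leq1$ and compact support in the interior of $B_i$,
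\[ \Bigl|\int_{B_i}w\,\frac{\partial h}{\partial x}\,dx\,dy\Bigr|\leq156. \]
\end{prop}

\subsection*{Proof of Proposition~\ref{key}}

Fix $i$ and drop it from $B_i$, $R_i^\epsilon$, and $\chi_i$. Give $X$ the $\CAT(0)$ metric $d_X$ coming from $|\cdot|_i$. Constants implied by $O(\cdot)$ may depend on $\Gamma$ and $h$, but not on $n$. We may pass to subsequences freely. In particular, we may discard those $n$ for which $\int_Bw^n_{\gamma_n}\partial_xh=0$, because if there are infinitely many of them, then there is nothing to prove.

We begin with the shape of $X$ near the band. The space $K(B)$ is a chain of tori glued along circles. So its universal cover is a union of planes glued along lines in the pattern of a tree. The function $\chi$ lifts to a real function that is affine on each plane and nonconstant on each gluing line. So its level sets are trees.

The spaces $K(R^0)$ and $K(R^1)$ are disjoint, and $K(R^\epsilon)$ meets $K(B)$ in the connected graph formed by the circles $T_e$, where $e$ runs over the rails in $R^\epsilon$. This graph is $\pi_1$-injective in $K(B)$, because $\chi$ is constant on it and the level sets above are trees. If $e$ and $e'$ are the two rails at a side vertex $v$, then Lemma~\ref{pattern} and the sign-forgetting map show that
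\begin{equation}\label{angle}
\{e^+,e^-\}\text{ and }\{e'^+,e'^-\}\text{ are at least }\pi+\delta\text{ apart in the link of }T_v\text{ in }K(R^\epsilon).
\end{equation}
So the graph is locally convex in $K(R^\epsilon)$, and is $\pi_1$-injective there too. Thus $X$ is a tree of spaces for the decomposition $K=K(R^0)\cup K(B)\cup K(R^1)$.

Let $Y\subset X$ be the copy of the universal cover of $K(B)$ that contains $\phi_n(B)$. Normalize the lift $\chi\colon Y\to\R$ so that $\chi\circ\phi_n=ny$ on $B$. Then $X$ is obtained from $Y$ by attaching disjoint simply connected subcomplexes $Z$. Each $Z$ is $\CAT(0)$ in its own path metric, and is attached along a tree $W$ that is convex in $Z$ and on which $\chi$ is constant. The tree $W$ is a union of lines lying over rails, and each of these lines lies in a flat of $Y$. A \emph{corner} of a geodesic in $W$ is a point at which it passes from one such line to another.

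\medskip
\noindent\emph{Moving the loop into $X$.}
Parametrize $\gamma_n$ at constant speed by $S^1=\R/\Z$. If $\iota\gamma_n$ misses $X$, then $w^n_{\gamma_n}=0$. So assume it meets $X$. Each excursion of $\iota\gamma_n$ out of $X$ has both ends on a straight line in a flat. Replace it by the segment of that line with the same ends, traversed at constant speed. The resulting loop $\beta_n$ is piecewise linear, is $O(n)$-Lipschitz, and has the same winding numbers about almost all points of $X$. Furthermore,
\begin{equation}\label{speed}
d(\beta_n(s),\beta_n(t))\leq26n|s-t|+o(n),
\end{equation}
uniformly in $s$ and $t$. This is clear when neither time lies inside an excursion. By Lemma~\ref{norms}, $d$ and $\nu$ agree up to $o(n)$ on each new segment, so \eqref{speed} also holds when $s$ and $t$ lie in the same closed excursion interval. The general case follows by adding at most three such inequalities.

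\medskip
\noindent\emph{Moving the loop into $Y$.}
Similarly, we may assume that $\beta_n$ meets $Y$. Call each of its excursions out of $Y$ a \emph{jump}. A jump runs in some $Z$ from a point $p\in W$ to a point $p'\in W$. Project it, by nearest-point projection in $Z$, to the geodesic $[p,p']\subset W$. At each time $s$ during the jump, let $\alpha_n(s)$ be the furthest point along $[p,p']$ that the projection has reached so far. At all other times put $\alpha_n(s)=\beta_n(s)$.

Then $\alpha_n$ is an $O(n)$-Lipschitz loop in $Y$ that traces finitely many straight segments. It has the same winding numbers as $\beta_n$ about almost all points of $Y$, and $\chi\circ\alpha_n$ is constant during each jump.

\begin{claim}\label{corner}
Let $o$ be a corner of $[p,p']$, and let $J$ be the interval of times during the jump at which $\alpha_n=o$. Then $d_X(\beta_n(s),o)=O(n|J|)$ for all $s\in J$.
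\end{claim}

\begin{proof}
There are times $s_1$ just before $J$ and $s_2$ just after $J$, as close to $J$ as we please, such that $x_1=\beta_n(s_1)$ projects strictly before $o$ and $x_2=\beta_n(s_2)$ projects strictly after $o$. Let $\bar x_1$ be the projection of $x_1$. If $x_1\neq\bar x_1$, then the triangle $x_1\bar x_1o$ in $Z$ has angle at least $\pi/2$ at $\bar x_1$. So in any case $\angle_o(x_1,p)\leq\pi/2$. Likewise $\angle_o(x_2,p')\leq\pi/2$. By \eqref{angle}, $\angle_o(x_1,x_2)\geq\delta$. The $\CAT(0)$ inequality gives
\[ d_Z(x_1,o)\sin\delta\leq d_Z(x_1,x_2)=O(n|s_2-s_1|). \]
Let $s_1$ and $s_2$ tend to the ends of $J$, and use that $\beta_n$ is $O(n)$-Lipschitz.
\end{proof}

Let $\mathcal T$ be the tree whose vertices are the flats of $Y$ and whose edges are the gluing lines. The flats that contain the triangles of $\phi_n(B)$ form a path in $\mathcal T$. The \emph{depth} of a flat is its distance from this path. A \emph{branch} is the union of the flats in one component of the complement of this path.

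Cut $S^1$ into finitely many closed arcs, some of which may be points. Label each arc by a flat that contains its image under $\alpha_n$, in such a way that consecutive labels are adjacent in $\mathcal T$. Call the passage from one arc to the next a \emph{switch}. The flats through any one point form a path of bounded length in $\mathcal T$. So we can arrange that switches in the interior of a jump occur only at corners, with boundedly many at each corner. Put
\[ \rho_n(s)=d_X(\alpha_n(s),\beta_n(s))/n, \]
and let $\eta_r^n$ be the sum of the values of $\rho_n$ at the switches between depths $r$ and $r+1$. The function $\rho_n$ vanishes outside the interiors of the jumps, and the intervals $J$ in Claim~\ref{corner} are disjoint. Therefore
\begin{equation}\label{errors}
\sum_{r\geq0}\eta_r^n=O(1).
\end{equation}

Let $E_r^n\subset S^1$ be the union of the arcs whose labels have depth at most $r$. Call the components of its complement \emph{$r$-gaps}. Provided $E_0^n$ is nonempty, each $r$-gap begins and ends with a switch across one and the same gluing line, which joins depths $r$ and $r+1$. During the gap $\alpha_n$ stays in one branch, and all labels of depth $r+1$ in the gap are the same flat.

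\medskip
\noindent\emph{The integral as a line integral.}
For $0\leq t\leq n$, the tree $\chi^{-1}(t)\subset Y$ contains the arc $\phi_n(\{y=t/n\})$. Define $h_n$ on this tree by retracting the tree to the arc and then applying $h\circ\phi_n^{-1}$. Put $h_n=0$ on all other levels. Then $h_n\colon Y\to[-1,1]$ is piecewise smooth and $O(1/n)$-Lipschitz. On each branch it is a function of $\chi$ alone, and the form $dh_n\wedge d\chi$ vanishes almost everywhere outside $\phi_n(B)$.

Put $H_n=h_n\circ\alpha_n$ and $f_n(s)=\bigl(\chi(\alpha_n(s))-\chi(\alpha_n(0))\bigr)/n$. Applying Stokes' theorem to a $2$-chain in $Y$ bounded by $\alpha_n$ gives
\begin{equation}\label{stokes}
\int_{S^1}H_n\,df_n=\pm\int_Bw^n_{\gamma_n}\frac{\partial h}{\partial x}\,dx\,dy.
\end{equation}
If $E_0^n$ is empty, then $\alpha_n$ lies in one branch and the left side is zero. So assume $E_0^n$ is nonempty.

\medskip
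\noindent\emph{Passing to the limit.}
The functions $f_n$, $H_n$, and $\rho_n$ are uniformly bounded and uniformly Lipschitz. Pass to a subsequence along which they converge uniformly to $f$, $H$, and $\rho$. Arrange also that, for every $r$, the sets $E_r^n$ converge to a closed set $E_r$ in the Hausdorff metric, and $\eta_r^n\to\eta_r$. By \eqref{errors}, $\sum_r\eta_r<\infty$. By \eqref{stokes}, it suffices to prove that $|\int H\,df|\leq156$.

By \eqref{sizes} and Lemma~\ref{norms}, we have $|d\chi|\leq6\nu$ on every flat of $Y$. Combining this with Lemma~\ref{norms} and \eqref{speed} yields a constant $C'$ with the following property. If $s_n\to s$ and $t_n\to t$, and $\alpha_n(s_n)$ and $\alpha_n(t_n)$ lie in a common flat of $Y$ for all large $n$, then
\begin{equation}\label{flat}
|f(s)-f(t)|\leq156|s-t|+C'\bigl(\rho(s)+\rho(t)\bigr).
\end{equation}

\begin{claim}\label{derivative}
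For every $r$, we have $|f'|\leq156$ almost everywhere on $E_r$.
\end{claim}

\begin{proof}
We first cover $E_r$ by countably many sets $E$ such that \eqref{flat} holds for all $s,t\in E$. The number of flats of depth $0$ does not depend on $n$. Sort the arcs of $E_0^n$ by label and pass to a further subsequence. The Hausdorff limits of the resulting sets cover $E_0$ and have the required property.

Next, let $I$ be a component of $S^1\setminus E_r$. Any two points of $I\cap E_{r+1}$ are limits of points of $E^n_{r+1}$. For large $n$ those points lie in the same $r$-gap, so their images lie in a common flat. Thus $I\cap E_{r+1}$ has the required property, and the cover exists by induction on $r$.

By \eqref{flat}, $f$ is $156$-Lipschitz on each set $E\cap\{\rho=0\}$. So $|f'|\leq156$ almost everywhere on that set. On the other hand, a compact arc on which $\rho>0$ lies within a single jump for all large $n$, and so $f$ is constant on it. Hence $f'=0$ wherever $\rho>0$.
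\end{proof}

Fix $r$, and let $I=(a,b)$ be a component of $S^1\setminus E_r$. It is the limit of $r$-gaps $(a_n,b_n)$. During such a gap $\alpha_n$ stays in a branch, where $h_n$ is a function of $\chi$ bounded by $1$. So
\[ \Bigl|\int_{a_n}^{b_n}H_n\,df_n\Bigr|\leq|f_n(b_n)-f_n(a_n)|. \]
The points $\alpha_n(a_n)$ and $\alpha_n(b_n)$ lie on the same gluing line. Taking limits and using \eqref{flat} gives
\[ \Bigl|\int_IH\,df\Bigr|\leq156|I|+C'\bigl(\rho(a)+\rho(b)\bigr). \]
Distinct components $I$ are limits of distinct gaps, and distinct gaps begin and end with distinct switches. So the sum of $\rho(a)+\rho(b)$ over all components is at most $\eta_r$. Adding the contribution of $E_r$, which Claim~\ref{derivative} bounds, we get
\[ \Bigl|\int_{S^1}H\,df\Bigr|\leq156+C'\eta_r. \]
As $\eta_r\to0$ when $r\to\infty$, this proves Proposition~\ref{key}. \qed

\subsection*{The isometric cycles}

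\begin{lem}\label{majority}
For all sufficiently large odd $n$, the following holds. For every closed edge-path $\gamma$ in $\Gamma$ with $|\gamma|\leq26\tau n$, there is an integer $a(\gamma)$ such that $w_\gamma^n=a(\gamma)$ on more than three quarters of $Q$.
\end{lem}

\begin{proof}
Suppose there are counterexamples $\gamma_n$ for infinitely many odd $n$. By (W2), we may assume that $w^n_{\gamma_n}$ converges in $L^1(D)$ to an integer-valued function $w$. The supremum over $h$ of the integral in Proposition~\ref{key} is the variation of $w$ in the $x$-direction. It equals the integral, over $s\in[0,1]$, of the essential variation of $w$ along the arc $\{\chi_i=s\}$ \cite[Theorem~3.103]{AFP00}. So this integral is at most $156$ for $i=1,2$.

Call a pair $(j,s)\in\{1,\dots,N\}\times[0,1]$ \emph{good} if $w$ is almost everywhere constant on the part of the arc $\{\chi_1=s\}$ that runs through row $j$. As $w$ is integer-valued, each $j$ for which $(j,s)$ is not good contributes at least $1$ to the variation along that arc. So the good pairs have measure at least $N-156$. The same holds for the pairs $(k,t)$ defined using $\chi_2$ and the columns.

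The points of $Q$ are parametrized by the pairs $((j,s),(k,t))$. On the product of the two good sets, $w$ agrees almost everywhere with a function of $(j,s)$ and also with a function of $(k,t)$. So it is almost everywhere constant there. This product makes up a proportion at least $(1-156/2000)^2>4/5$ of $Q$. By $L^1$ convergence and integrality, $w^n_{\gamma_n}$ takes the same value on more than three quarters of $Q$ when $n$ is large. This is a contradiction.
\end{proof}

We can now prove part~(2) of Theorem~\ref{main}. It suffices to treat large odd $n$. The loop $\phi_n(\partial D)$ has winding number $1$ about almost every point of $\phi_n(D)$. It consists of straight segments in flats, and their total $\nu$-length is at most $25n$ by \eqref{sizes} and Lemma~\ref{norms}. By the same lemma, there is a constant $k$ such that $d(x,y)\leq\frac{26}{25}\nu(y-x)$ whenever $x$ and $y$ lie in a common flat and $\nu(y-x)\geq k$. Cut the segments into pieces with $\nu$-lengths between $k$ and $2k$. Apply $\kappa$ to the cut points and join consecutive images by geodesics in $\Gamma$. The result is a closed edge-path $\gamma_0$ with $|\gamma_0|\leq26\tau n$.

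As cycles, $\iota\gamma_0$ and $\phi_n(\partial D)$ differ by a sum of $O(n)$ loops of bounded length. In any flat, each of these loops has nonzero winding number only on a set of bounded area. So $w^n_{\gamma_0}=1$ outside a subset of $D$ of area $O(1/n)$, and hence $a(\gamma_0)=1$.

Among the closed edge-paths of length at most $26\tau n$ with $a\neq0$, let $\gamma$ be a shortest one. By (W1), $|\gamma|\geq n/C$ for a constant $C$ independent of $n$. Suppose $\gamma$ is not an isometrically embedded cycle. Then two of its vertices are joined in $\Gamma$ by a path shorter than both arcs of $\gamma$ between them. This path splits $\gamma$ into two strictly shorter closed edge-paths $\gamma'$ and $\gamma''$, and
\[ w^n_\gamma=w^n_{\gamma'}+w^n_{\gamma''} \]
almost everywhere. Three subsets of $Q$, each covering more than three quarters of it, meet in a set of positive measure. So Lemma~\ref{majority} gives $a(\gamma)=a(\gamma')+a(\gamma'')$. One of the two terms on the right is nonzero, contrary to the choice of $\gamma$. Thus $\gamma$ is an isometrically embedded cycle of length between $n/C$ and $26\tau n$, and Theorem~\ref{main} is proved. \qed

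\end{document}
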